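\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathrm{I}}
\newcommand{\two}{\mathrm{II}}

\title{Singular Surfaces with Integrable Frames\\ from Pairs of Pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
A normal complex surface with a free tangent sheaf is smooth if the sheaf has a commuting basis, or if one member of a basis has a holomorphic first integral. Do meromorphic first integrals also force smoothness? They do not, even if every member of the basis has one. We construct a singular normal surface germ whose tangent sheaf has a basis $g_1\,\partial/\partial F_1,\ g_2\,\partial/\partial F_2$, with all four functions meromorphic. Thus the Lipman--Zariski conjecture, to which a counterexample was recently announced, fails already in its meromorphically integrable case, in every dimension at least two. The construction is explicit and independent of the earlier counterexample. Its obstructions reduce to three identities between rational numbers.
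\end{abstract}

\section{Introduction}

\begin{figure}[t]
\centering
\small
\begin{tabular}{ccccc}
\fbox{\parbox{3.7cm}{\centering Commuting frames\\ force smoothness\\ J\"order \cite{Jorder}}}
& $\subset$ &
\fbox{\parbox{3.7cm}{\centering Integrable frames\\ allow singularities\\ \textbf{Theorem \ref{main}}}}
& $\subset$ &
\fbox{\parbox{3.7cm}{\centering Arbitrary frames\\ allow singularities\\ OpenAI \cite{OpenAI}}}
\end{tabular}
\caption{Three forms of the Lipman--Zariski problem.}
\label{fig}
\end{figure}

Near a smooth point of a complex space, the module of vector fields has the basis $\partial/\partial F_1,\dots,\partial/\partial F_m$, where the $F_i$ are holomorphic coordinates. Suppose that a normal germ has a basis of the form $g_1\,\partial/\partial F_1,\dots,g_m\,\partial/\partial F_m$, where the $F_i$ and $g_i$ are only meromorphic. We call this an \emph{integrable frame}. Must the germ be smooth? We show that it need not be.

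The question is a case of the Lipman--Zariski conjecture \cite{Lipman}, which predicted that any complex variety with a locally free tangent sheaf is smooth. The conjecture was proved for hypersurfaces by Scheja and Storch \cite{SchejaStorch}, for positively graded rings by Hochster \cite{Hochster}, and for local complete intersections by K\"allstr\"om \cite{Kallstrom}. A second line of work proceeds by extending differential forms to a resolution. In this way van Straten and Steenbrink \cite{SvS} and Flenner \cite{Flenner} dealt with singular loci of codimension at least three, Druel \cite{Druel} and Graf and Kov\'acs \cite{GrafKovacs} with log canonical singularities, and Bergner and Graf \cite{BergnerGraf} with surface singularities of small genus. In September 2026, however, a preprint of OpenAI \cite{OpenAI} gave a singular normal surface with a free tangent sheaf.

It remains to understand which conditions on a basis do force smoothness, and the known ones are conditions of integrability (Figure \ref{fig}). J\"order \cite{Jorder} proved that a commuting basis suffices. Following the appearance of \cite{OpenAI}, Corr\^ea \cite{Correa} asked what constraints a singularity places on the foliations defined by a basis. He proved that, on a singular surface, each of them is dicritical. This rules out holomorphic first integrals but leaves open meromorphic ones. Theorem \ref{main} settles that case: both foliations can be pencils, and the two fields can commute after each is rescaled by a meromorphic function.

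The closest earlier work is \cite{OpenAI}. As is done there, we reglue a neighbourhood of a negative curve, contract the curve by Grauert's criterion, and control terms of high order by the theorem on formal functions. In \cite{OpenAI} the vector fields are obtained by lifting finite jets, and the theorem says nothing about their first integrals. Here the two first integrals come first, and they are the coordinates in which the gluing is done. The tangent sheaf is therefore a sum of two rank one sheaves from the outset. What has to be shown is that both summands become trivial on a finite cover, and this is an additive Cousin problem. No result of \cite{OpenAI} is used.

\medskip
\noindent\textbf{Conventions:} We work with complex analytic spaces, and we freely shrink representatives of germs at a point or along a compact curve. A \textbf{radical function} $f$ on a normal space is a formal $M$-th root of a nonzero meromorphic function $f^M$, for some $M\geq 1$. Its local branches differ by roots of unity. It has a $\mathbb{Q}$-divisor $\dv f=\frac1M\dv f^M$ and a single-valued logarithmic differential $\dlog f=\frac1M\, d(f^M)/f^M$. Intersection numbers on normal surfaces are those of Mumford \cite{Mumford}.

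\section{Frames and First Integrals}\label{framesec}

In this section we recall what is known about integrable frames, and we give a criterion for producing one on a finite cover. For a normal germ $(X,x)$, write $T_{X,x}$ for the module of germs of holomorphic vector fields. By normality, a vector field on the smooth locus extends uniquely to $X$.

\begin{definition}
A \textbf{frame} on a normal germ $(X,x)$ of dimension $m$ is a basis $v_1,\dots,v_m$ of the $\OO_{X,x}$-module $T_{X,x}$. A \textbf{first integral} of a vector field $v$ is a nonconstant meromorphic function $F$ with $v(F)=0$. A frame is \textbf{integrable} if there are meromorphic germs $F_1,\dots,F_m$ such that
\[ dF_1\wedge\dots\wedge dF_m\neq 0 \qquad\text{and}\qquad v_i(F_j)=0\quad\text{for } i\neq j. \]
\end{definition}

For an integrable frame we have $v_i=g_i\,\partial/\partial F_i$ with $g_i=v_i(F_i)$, so the fields $v_i/g_i$ commute. The next two theorems are quoted for comparison only.

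\begin{theorem}\cite[Theorem 1.1]{Jorder}\label{jorder}
A normal germ which has a frame of pairwise commuting vector fields is smooth.
\end{theorem}

\begin{theorem}\cite[Theorem A]{Correa}\label{correa}
Let $v$ belong to a frame on a singular normal surface germ. Then some exceptional curve of the minimal good resolution is \textbf{dicritical} for $v$, that is, not invariant under the foliation defined by $v$.
\end{theorem}

\begin{example}
The following cases show where the difficulty lies.
\begin{enumerate}
\item A holomorphic first integral is constant on each exceptional curve, so all these curves are invariant. By Theorem \ref{correa}, a normal surface germ is smooth once one member of a frame has a holomorphic first integral.
\item Let $C$ be a compact curve of genus at least two, and contract the diagonal of $C\times C$. The two projections give foliations with meromorphic first integrals, transverse away from the singular point. They split the tangent sheaf into two summands of rank one. For an integrable frame one needs, in addition, that both summands be free.
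\end{enumerate}
\end{example}

It will be convenient to work with one-forms and to allow their coefficients to be multivalued.

\begin{proposition}\label{criterion}
Let $f_1,f_2,\Psi_1,\Psi_2$ be radical functions on a normal surface germ $(B,b)$, and put $\alpha_i=\Psi_i\dlog f_i$. Suppose that each point of $B\setminus\{b\}$ has a neighbourhood, with coordinates $(z,w)$, on which one of the following holds:
\begin{itemize}
\item[\textbf{[F.1]}] The divisors of $\Psi_1$ and $\Psi_2$ are integral, and $\alpha_1,\alpha_2$ are holomorphic and pointwise independent.
\item[\textbf{[F.2]}] Up to exchanging the indices, $\dv\Psi_1=\frac12\{z=0\}$ and $\dv\Psi_2=0$. For some constant $c$ the forms $\dlog f_1-c\,dz/z$ and $\dlog f_2$ are holomorphic, and $z\dlog f_1\wedge\dlog f_2$ has no zeros.
\end{itemize}
Then there is a finite surjective map $(X,x)\to(B,b)$ from a normal surface germ such that $\alpha_1,\alpha_2$ become single-valued and are dual, on $X\setminus\{x\}$, to an integrable frame of $(X,x)$.
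\end{proposition}

\begin{proof}
Let $\OO_{X,x}$ be the normalization of $\OO_{B,b}$ in the field obtained by adjoining $\Psi_1$ and $\Psi_2$. Over a neighbourhood of type \textbf{[F.1]} the cover is unramified. Over one of type \textbf{[F.2]}, each local component of the cover is given by $z=\tilde z^{2}$. There $\Psi_1$ is a unit times $\tilde z$, and $\Psi_2$ is a unit. Hence both $\alpha_i$ are holomorphic, and $\alpha_1\wedge\alpha_2$ is a unit times
\[ \tilde z\,\frac{dz}{z}\wedge dw=2\,d\tilde z\wedge dw. \]
So $\alpha_1,\alpha_2$ trivialize the cotangent bundle of $X\setminus\{x\}$.

Let $v_1,v_2$ be the dual vector fields. They extend across $x$. Any vector field $v$ equals $\alpha_1(v)v_1+\alpha_2(v)v_2$, and the two coefficients extend across $x$ by normality. Thus $v_1,v_2$ is a frame. Choose $M$ so that $F_i=f_i^M$ is meromorphic for both $i$. Then $dF_i$ is a nonzero meromorphic multiple of $\alpha_i$, so the frame is integrable.
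\end{proof}

\section{Cones and their Logarithmic Forms}\label{conesec}

In this section we describe the local pieces of the construction. Each is a weighted cone over $\PP^1$ carrying two logarithmic one-forms. From now on we fix
\[ n=\frac{209}{10},\qquad \delta=\frac{30}{13},\qquad (D_1,D_2,D_3)=\Big(\frac12,\,0,\,\frac{102}{5}\Big),\qquad (d_1,d_2,d_3)=(2,1,5). \]
Thus $D_1+D_2+D_3=n$, and $d_i$ is the denominator of $D_i$. There are two \textbf{types} of piece, with the following parameters:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
\text{type} & y & (\varepsilon_1,\varepsilon_2,\varepsilon_3) & (d_1\varepsilon_1,d_2\varepsilon_2,d_3\varepsilon_3)\\ \hline
\one & 123/121 & (\frac12,\frac12,\frac15) & (1,\frac12,1)\\
\two & 121/123 & (\frac12,1,\frac1{10}) & (1,1,\frac12)
\end{array}
\]
For either type, put
\[ c_1=\frac12-\frac y6,\qquad c_2=-\frac12-\frac y6,\qquad c_3=\frac y3,\qquad C=\sum_i c_i^2,\qquad \lambda=\frac{n(1-y^2)}{8}. \]
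The $c_i$ are distinct and nonzero, their sum is zero, and $\lambda\neq0$. Let $\xi$ be the coordinate on $\PP^1$, let $q_i$ be the point $\xi=1/c_i$, and let $D=\sum_i D_iq_i$.

\begin{definition}
The \textbf{cone} of the given type is the affine surface
\[ A=\operatorname{Spec}\bigoplus_{k\geq0}H^0\big(\PP^1,\OO(\lfloor kD\rfloor)\big)\,\sigma^k, \]
where sections are regarded as rational functions of $\xi$. Its vertex is denoted by $o$.
\end{definition}

We use the standard description of such cones, due to Pinkham \cite{Pinkham} and Demazure \cite{Demazure}. The surface $A$ is normal, $A\setminus\{o\}$ is smooth, and the fibres of $\xi:A\setminus\{o\}\to\PP^1$ are the $\CC^*$-orbits. Let $L_i$ be the reduced fibre over $q_i$, and $L_0$ the fibre over $0$. Near a point of $L_i$, for $i=1,2,3$, there are coordinates $(z,w)$ with $w\neq0$ such that
\begin{equation}\label{chart}
1-c_i\xi=z^{d_i},\qquad \sigma=wz^{d_iD_i}.
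\end{equation}
Away from these three fibres, $(\sigma,\xi)$ identifies $A\setminus\{o\}$ with $\CC^*\times(\PP^1\setminus\{q_1,q_2,q_3\})$. The weighted blow-up $\tilde A\to A$ of the vertex has one exceptional curve $E\cong\PP^1$, with $E^2=-n$. The functions $(\sigma,\xi)$ are coordinates on $\tilde A$ near the point $\xi=0$ of $E$, and $E=\{\sigma=0\}$ there.

Consider the vectors
\[ a^+=\Big(\frac{n(1+y)}2,\frac{n(1-y)}2,0\Big),\quad a^-=(0,0,n),\quad \varepsilon^+=(\varepsilon_1,\varepsilon_2,0),\quad \varepsilon^-=(0,0,\varepsilon_3), \]
and put
\[ \kappa^\pm=\frac1n\Big(\sum_i\varepsilon_i^\pm-\delta\Big),\qquad \gamma^\pm=\varepsilon^\pm-\kappa^\pm a^\pm. \]
The entries of $a^\pm$ add up to $n$, so those of $\gamma^\pm$ add up to $\delta$. Define radical functions on $A$ by
\begin{equation}\label{localfunctions}
f^\pm=\sigma\prod_{i=1}^3(1-c_i\xi)^{a_i^\pm-D_i},\qquad
\Phi^\pm=(f^\pm)^{\kappa^\pm}\,\xi^{-\delta}\prod_{i=1}^3(1-c_i\xi)^{\gamma_i^\pm}.
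\end{equation}
For small $\xi$ we take principal branches of the powers of $1-c_i\xi$. This makes $f^\pm$ holomorphic near $(\sigma,\xi)=(0,0)$.

\begin{proposition}\label{cone}
The following hold on $A\setminus\{o\}$.
\begin{enumerate}
\item The form $\dlog f^+$ is holomorphic outside $L_1\cup L_2$, and $\dlog f^-$ is holomorphic outside $L_3$. Along each of its polar curves, each form is a constant multiple of $dz/z$ plus a holomorphic form.
\item The divisor of $\dlog f^+\wedge\dlog f^-$ is $L_0-L_1-L_2-L_3$.
\item The divisor of $\Phi^\pm$ is $-\delta L_0+\sum_{i=1}^3 d_i\varepsilon_i^\pm L_i$.
\item For small $\xi$, we have $\log(f^-/f^+)=\lambda\xi^2+\frac14\lambda C\xi^4+O(\xi^5)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\sum_i(a_i^\pm-D_i)=0$ and $\sum_i\gamma_i^\pm=\delta$, the functions $f^\pm$ and $\Phi^\pm$ have order zero along the fibre $\xi=\infty$. In the chart \eqref{chart}, $f^\pm$ is a unit times $z^{d_ia_i^\pm}$. This proves (1). It also shows that $\Phi^\pm$ has order $d_i(\kappa^\pm a_i^\pm+\gamma_i^\pm)=d_i\varepsilon_i^\pm$ along $L_i$, which proves (3).

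Put $m_j=\sum_i(a_i^+-a_i^-)c_i^j$, so that $\log(f^-/f^+)=\sum_{j\geq1}m_j\xi^j/j$. We have $m_0=0$, and
\[ m_1=n\Big(\frac y2-\frac y6-\frac y3\Big)=0,\qquad
m_2=n\Big(\frac14+\frac{y^2}{36}-\frac{y^2}{6}-\frac{y^2}{9}\Big)=2\lambda. \]
As the $c_i$ add up to zero, they satisfy $c_i^3=\frac12Cc_i+c_1c_2c_3$. Hence $m_3=0$ and $m_4=C\lambda$, which proves (4).

The form $\dlog(f^-/f^+)$ comes from $\PP^1$, where it has exactly three poles, all simple. It therefore has just one zero, and by (4) this is $\xi=0$. So
\[ \dlog f^+\wedge\dlog f^-=\frac{d\sigma}{\sigma}\wedge\frac{2\lambda\,\xi\,d\xi}{\prod_i(1-c_i\xi)}, \]
and (2) follows from \eqref{chart}.
\end{proof}

\section{A Surface with Two Pencils}\label{gluesec}

Our aim in this section is to attach four cones to a rational curve so that the functions $f^\pm$ extend over the resulting surface. We then solve a Cousin problem on that surface.

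We first choose the points of attachment. For each type define
\begin{equation}\label{rdef}
r^\pm=-\sum_i\gamma_i^\pm c_i,\qquad \tau=\frac1{r^++r^-},\qquad s=\frac{r^+-r^-}{r^++r^-}.
\end{equation}
We attach a subscript $\nu\in\{\one,\two\}$ when the type matters. The parameters of Section \ref{conesec} were chosen to make the following true.

\begin{proposition}\label{numbers}
The numbers in \eqref{rdef} are defined, with $s_\one=-13/27$ and $s_\two=-3159/1681$. Moreover:
\begin{itemize}
\item[\textbf{[N.0]}] $\displaystyle\sum_\nu(\kappa_\nu^++\kappa_\nu^-)=2-\delta$;
\item[\textbf{[N.1]}] $\displaystyle\sum_\nu\frac{(r_\nu^+)^2-(r_\nu^-)^2}{\lambda_\nu}=0$;
\item[\textbf{[N.2]}] $\displaystyle\sum_\nu\frac1{\lambda_\nu}\sum_i(\gamma_{\nu,i}^+-\gamma_{\nu,i}^-)\,c_{\nu,i}^2=\delta$.
\end{itemize}
\end{proposition}

\begin{proof}
The calculation is in Appendix \ref{appendix}.
\end{proof}

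From now on $s$ without a subscript denotes a variable. Let $P(s)=c\,(s^2-s_\one^2)(s^2-s_\two^2)$, with $c\neq0$ to be chosen. Its set of roots $S=\{\pm s_\one,\pm s_\two\}$ has four elements. The two numbers $P'(s_\nu)/s_\nu$ are nonzero and opposite. By \textbf{[N.1]}, so are the two numbers
\[ \frac{\lambda_\nu\tau_\nu^2}{s_\nu}=\frac{\lambda_\nu}{(r_\nu^+)^2-(r_\nu^-)^2}. \]
We may therefore choose $c$ so that
\begin{equation}\label{tau}
P'(s_\nu)=\lambda_\nu\tau_\nu^2\qquad\text{for both types }\nu.
\end{equation}

Let $W$ be the blow-up of $\CC^2$ at the origin, with exceptional curve $\Gamma$, and use the chart $(u_0,u_1)=(t,st)$. The function $H=t^4P(s)$ is a quartic form in $u_0,u_1$. Its Hamiltonian vector field is
\[ \Delta=\frac14\Big(\frac{\partial H}{\partial u_0}\frac{\partial}{\partial u_1}-\frac{\partial H}{\partial u_1}\frac{\partial}{\partial u_0}\Big)
=t^2P(s)\frac{\partial}{\partial s}-\frac14t^3P'(s)\frac{\partial}{\partial t}. \]
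Let $G$ be the time-one flow of $\Delta$. It is defined near $\Gamma$ and fixes $\Gamma$ pointwise. The two pencils are $s$ and $s\circ G$. We have
\begin{equation}\label{transverse}
s\circ G=s+t^2P(s)+O(t^4),\qquad \frac1s\circ G=\frac1s-u_1^2\,\frac{P(s)}{s^4}+O(u_1^4).
\end{equation}
Hence, near any point of $\Gamma\setminus S$, the two pencils are transverse off $\Gamma$. Put
\[ f_1=P(s),\qquad f_2=P(s\circ G). \]
Since $G$ preserves $H$, the quotient $f_2/f_1=(t/(t\circ G))^4$ is a holomorphic unit near $\Gamma\setminus\{\infty\}$, and $\log(f_2/f_1)=t^2P'(s)+O(t^4)$.

For $p\in S$ the line $s=p$ is invariant under $\Delta$. On it, the function $\theta=t^2P'(p)$ satisfies $\Delta\theta=-\theta^2/2$, so $\theta\circ G=\theta/(1+\theta/2)$. Therefore
\begin{equation}\label{line}
\log(f_2/f_1)=2\log(1+\theta/2)\qquad\text{on the line } s=p.
\end{equation}

Since $P$ is even, the reflection $\rho(s,t)=(-s,t)$ reverses $\Delta$. It follows that $\iota=\rho\circ G$ is an involution. It exchanges $f_1$ with $f_2$, it exchanges the lines $s=p$ and $s=-p$ for $p\in S$, and $t\circ\iota=t+O(t^3)$.

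We can now glue. The pair $\big(f_1,\sqrt{\log(f_2/f_1)}\big)$ is a coordinate system on $W$ at $(s_\nu,0)$. By Proposition \ref{cone}.4, the pair $\big(f^+,\sqrt{\log(f^-/f^+)}\big)$ is a coordinate system on $\tilde A_\nu$ at $(0,0)$. Identify the two systems. By \eqref{tau}, the sign of the square root can be chosen so that $\partial\xi/\partial t=\tau_\nu$ at the centre. At $(-s_\nu,0)$ attach a second copy of $\tilde A_\nu$, using this identification composed with $\iota$. Thus, on a small bidisc around $(p,0)$ with $p=\pm s_\nu$,
\begin{equation}\label{gluing}
f_1=f^\pm,\qquad f_2=f^\mp,\qquad \{t=0\}=\{\xi=0\},\qquad \{s=p\}=\{\sigma=0\},
\end{equation}
and $\partial\xi/\partial t=\tau_\nu$ at $(p,0)$.

Plumbing along these four bidiscs produces a neighbourhood of a tree of curves, consisting of $\Gamma$ and four copies of $E$. Contract each copy of $E$ back to the vertex of its cone, and call the resulting normal surface $Y$. We keep the name $\Gamma$ for the image of $\Gamma$. It is still a smooth rational curve, because $\sigma$ is holomorphic on each cone and restricts to a coordinate on $\Gamma$. Note that $Y\setminus\Gamma$ is smooth. By construction, $f_1$ and $f_2$ extend to radical functions on $Y$, and $\iota$ extends to an involution of $Y$ which exchanges them.

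Before the contraction we had $\Gamma^2=-1$, $\Gamma\cdot E=1$ and $E^2=-n$. So on $Y$ we have $\Gamma^2=-1+4/n<0$. The preimage of $\Gamma$ in a resolution of $Y$ therefore has a negative definite intersection matrix. By Grauert's criterion \cite{Grauert62}, a connected compact curve with this property contracts to a normal point. We obtain a proper map
\[ \pi:(Y,\Gamma)\longrightarrow(B,b) \]
onto a normal surface germ, which is an isomorphism off $\Gamma$.

Cover $Y$ by four small disjoint neighbourhoods $Y_p$ of the vertices, $p\in S$, and an open set $Y_0\subset W$. Here $Y_0$ is a thin neighbourhood of the complement in $\Gamma$ of four still smaller closed discs, and $Y_0\cap Y_p$ lies in the bidisc at $p$. We may assume that $\iota(Y_0)=Y_0$ and $\iota(Y_p)=Y_{-p}$.

\begin{proposition}\label{cousin}
For each $p\in S$, let $g_p(s,t)$ be holomorphic on the bidisc at $p$. Suppose that there are polynomials $\ell_1,\ell_2$, with $\deg\ell_j\leq j$, such that
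\[ g_p(p,t)=g_p(p,0)+\ell_1(p)\,t+\ell_2(p)\,t^2+O(t^3)\qquad\text{for all }p\in S. \]
Then, after shrinking $Y$, there are $h_0\in\OO(Y_0)$ and $h_p\in\OO(Y_p)$ with $g_p=h_0-h_p$ on $Y_0\cap Y_p$.
\end{proposition}

\begin{proof}
Let $\II_j=\OO_Y(-j\Gamma)$ be the coherent sheaf of functions that vanish to order at least $j$ along $\Gamma$. We first show that $(R^1\pi_*\II_3)_b=0$.

On each cone put $\xi'=\xi/(1-c_3\xi)$. Since $D\geq20\,q_3$, the function $\sigma^k\xi'^{\,j}$ is holomorphic on the cone for $0\leq j\leq20k$. The sheaf $\II_j/\II_{j+1}$ is torsion-free of rank one on $\Gamma$, so it is a line bundle. Away from $S$ it agrees with the $j$-th power $\OO_\Gamma(j)$ of the conormal bundle of $\Gamma$ in $W$. At $p\in S$ it contains the class of $\sigma^k\xi'^{\,j}$ with $k=\lceil j/20\rceil$. By \eqref{gluing}, this class is a unit times $(s-p)^kt^j$. Hence
\[ \deg(\II_j/\II_{j+1})\geq j-4\lceil j/20\rceil\geq-1\qquad\text{for } j\geq3. \]
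It follows that $H^1(\II_3/\II_j)=0$ for all $j\geq3$.

The divisor $209\,\Gamma$ is Cartier, since on each cone it is the divisor of $\sigma^{10}\xi^{209}\prod_i(1-c_i\xi)^{-10D_i}$. So $\II_{3+209k}=\II_{209}^k\II_3$. As $\II_{209}$ and $\mathfrak m_b\OO_Y$ have the same zero set, these subsheaves are cofinal with the $\mathfrak m_b^k\II_3$. By the theorem on formal functions \cite{Grauert60}, the completion of the finite module $(R^1\pi_*\II_3)_b$ is $\varprojlim_j H^1(\II_3/\II_j)=0$. This proves the claim.

It now suffices to move the cocycle $(g_p)$ into $\II_3$ by a coboundary. The function $\ell=\ell_1(s)t+\ell_2(s)t^2$ is a polynomial in $u_0,u_1$, so it is holomorphic on $Y_0$. Expand $g_p-\ell$ in the coordinates $(\sigma,\xi')$. On $\sigma=0$ it is constant modulo $\xi'^{\,3}$, so
\[ g_p-\ell=g_p(p,0)+\sum_{j=0}^2\beta_{p,j}(\sigma)\,\sigma\xi'^{\,j}+O(\xi'^{\,3}) \]
with $\beta_{p,j}$ holomorphic. All terms on the right except the remainder are holomorphic on $Y_p$. Thus the class of $(g_p)$ in $(R^1\pi_*\OO_Y)_b$ comes from $(R^1\pi_*\II_3)_b=0$. The first \v{C}ech cohomology of any open cover injects into sheaf cohomology, so $(g_p)$ is a coboundary on a smaller neighbourhood of $\Gamma$.
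\end{proof}

\section{Integrable Frames and Singular Surfaces}\label{mainsec}

It remains to find the coefficients $\Psi_1,\Psi_2$ required by Proposition \ref{criterion}. Thanks to the involution, we need only find $\Psi_1$. For $p=\pm s_\nu$, write
\[ \Phi_p=\Phi_\nu^\pm,\qquad \kappa_p=\kappa_\nu^\pm,\qquad \gamma_p=\gamma_\nu^\pm,\qquad \lambda_p=\pm\lambda_\nu. \]
Since $P'$ is odd, \eqref{tau} gives $P'(p)=\lambda_p\tau_\nu^2$ for all four points. On $Y_0$ consider the radical function
\[ \Phi_0=\frac{t^{-\delta}}{P'(s)}\prod_{p\in S}(s-p)^{\kappa_p}. \]
It satisfies
\begin{equation}\label{generic}
\Phi_0\dlog f_1=t^{-\delta}\prod_{p\in S}(s-p)^{\kappa_p}\,\frac{ds}{P(s)}.
\end{equation}
For finite $s$, this is locally a unit times $t^{-\delta}ds$ on $Y_0$. Near $s=\infty$ substitute $t=u_1/s$. By \textbf{[N.0]}, $\Phi_0$ is then a unit times $u_1^{-\delta}s^{-1}$, and \eqref{generic} is a unit times $u_1^{-\delta}\,d(1/s)$. Hence on $Y_0\setminus\Gamma$ the divisor of $\Phi_0$ is integral, and the form \eqref{generic} is holomorphic and has no zeros.

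\begin{proposition}\label{psi}
There is a radical function $\Psi_1$ on $Y$ which is a holomorphic unit times $\Phi_0$ on $Y_0$, and a holomorphic unit times $\Phi_p$ on each $Y_p$.
\end{proposition}

\begin{proof}
Fix $p=\pm s_\nu$, and drop the subscript $\nu$. By \eqref{localfunctions} and \eqref{gluing}, on the bidisc at $p$ we have
\[ \frac{\Phi_p}{\Phi_0}=e_p(s)\,\Big(\frac{\tau t}{\xi}\Big)^{\delta}\prod_i(1-c_i\xi)^{\gamma_{p,i}}, \]
where $e_p$ is a unit depending only on $s$. So a branch $g_p$ of $\log(\Phi_p/\Phi_0)$ is holomorphic on the bidisc. We check the hypothesis of Proposition \ref{cousin}.

Restrict to the line $s=p$, where $\theta=\lambda_p\tau^2t^2$. By \eqref{line} and Proposition \ref{cone}.4,
\[ \theta-\frac14\theta^2+O(\theta^3)=\lambda_p\xi^2+\frac14\lambda_pC\xi^4+O(\xi^5). \]
Solving for $\theta$ and taking the square root with $\partial\xi/\partial t=\tau$, we find
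\[ \tau t=\xi\Big(1+\frac{C+\lambda_p}{8}\,\xi^2+O(\xi^3)\Big). \]
In particular $\xi=\tau t+O(t^3)$. Therefore $g_p(p,t)=g_p(p,0)+g_{p,1}t+g_{p,2}t^2+O(t^3)$, where
\[ g_{p,1}=\tau r^\pm,\qquad g_{p,2}=\tau^2\Big(\frac{\delta(C+\lambda_p)}8-\frac12\sum_i\gamma_{p,i}c_i^2\Big). \]

By \eqref{rdef}, we have $\tau_\nu r_\nu^\pm=(1\pm s_\nu)/2$. So $g_{p,1}=\ell_1(p)$ for all $p\in S$, with $\ell_1(s)=(1+s)/2$.

Let $\ell_2$ be the polynomial of degree at most three with $\ell_2(p)=g_{p,2}$ for $p\in S$. By Lagrange interpolation, its cubic coefficient is $\sum_p g_{p,2}/P'(p)$. Now
\[ \frac{g_{p,2}}{P'(p)}=\frac\delta8+\frac{\delta C}{8\lambda_p}-\frac1{2\lambda_p}\sum_i\gamma_{p,i}c_i^2. \]
The middle terms for $p$ and $-p$ cancel. By \textbf{[N.2]}, the sum over the four points is $\delta/2-\delta/2=0$. Hence $\deg\ell_2\leq2$.

Proposition \ref{cousin} now gives $g_p=h_0-h_p$. For sufficiently divisible $M$, the meromorphic functions $(e^{h_0}\Phi_0)^M$ and $(e^{h_p}\Phi_p)^M$ agree on the overlaps. Together they define $\Psi_1^M$.
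\end{proof}

Combining this with the criterion of Section \ref{framesec} gives our main result.

\begin{theorem}\label{main}
There is a singular normal complex surface germ $(X,x)$ with an integrable frame. That is,
\[ T_{X,x}=\OO_{X,x}\,v_1\oplus\OO_{X,x}\,v_2, \]
and there are meromorphic germs $F_1,F_2$ with $dF_1\wedge dF_2\neq0$ and $v_1(F_2)=v_2(F_1)=0$.
\end{theorem}

\begin{proof}
Put $\Psi_2=\Psi_1\circ\iota$ and $\alpha_i=\Psi_i\dlog f_i$, so that $\alpha_2=\iota^*\alpha_1$. Since $\pi$ is a proper modification, the $f_i$ and $\Psi_i$ are radical functions on $B$. We verify the hypothesis of Proposition \ref{criterion} on $B\setminus\{b\}=Y\setminus\Gamma$.

On $Y_0\setminus\Gamma$, the discussion after \eqref{generic} shows that the divisors of $\Psi_1$ and $\Psi_2$ are integral. It also shows that $\alpha_1$ and $\alpha_2$ are holomorphic forms without zeros which define the pencils $s$ and $s\circ G$. They are independent by \eqref{transverse}. So \textbf{[F.1]} holds there.

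On $Y_p$, up to exchanging the indices, $(f_1,f_2)=(f^+,f^-)$ and $(\Psi_1,\Psi_2)$ agrees with $(\Phi^+,\Phi^-)$ up to units. Apply Proposition \ref{cone}, noting that $L_0\cap Y_p\subset\Gamma$. Outside $L_1\cup L_2\cup L_3$ we get \textbf{[F.1]}. Along $L_i$, just one of the two logarithmic forms has a pole, and their wedge product has a simple pole. The coefficient of that form vanishes to order $d_i\varepsilon_i$, and the other coefficient is a unit. So \textbf{[F.1]} holds if $d_i\varepsilon_i=1$, and \textbf{[F.2]} holds if $d_i\varepsilon_i=\frac12$. By the table in Section \ref{conesec}, these are the only cases.

Proposition \ref{criterion} now provides a normal finite cover $(X,x)$ of $(B,b)$ with an integrable frame. Suppose that $X$ were smooth at $x$. By Hartogs' theorem $\alpha_1\wedge\alpha_2$ would extend across $x$, and so it would be square integrable near $x$. The density $|\alpha_1\wedge\alpha_2|^2$ is single-valued on $Y\setminus\Gamma$, and it would then be integrable near $\Gamma$. But by \eqref{transverse} and \eqref{generic}, near a general point of $\Gamma$ the form $\alpha_1\wedge\alpha_2$ is a unit times
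\[ t^{1-2\delta}\,ds\wedge dt=t^{-47/13}\,ds\wedge dt, \]
which is not square integrable. Hence $x$ is a singular point.
\end{proof}

\begin{corollary}
For every $m\geq2$ there is a singular normal germ of dimension $m$ with an integrable frame. In particular, Theorem \ref{jorder} becomes false if the fields are only required to commute after multiplication by nonzero meromorphic functions.
\end{corollary}

\begin{proof}
Take $X\times\CC^{m-2}$. Add the coordinate vector fields of $\CC^{m-2}$ to $v_1,v_2$, and add the coordinate functions to $F_1,F_2$.
\end{proof}

\section{Conclusion}

For normal surfaces, the role of first integrals in the Lipman--Zariski problem is now clear. One holomorphic first integral in a frame forces smoothness, by Corr\^ea's theorem, whereas meromorphic first integrals for the whole frame do not. The two pencils also make the obstructions easy to see: \textbf{[N.0]} is a condition on degrees, and \textbf{[N.1]} and \textbf{[N.2]} allow interpolation at four points by a linear and a quadratic polynomial.

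Some questions remain. Our theorem concerns analytic germs, and we have not shown that $F_1$ and $F_2$ can be taken to be rational functions on an algebraic model of $X$. Can they? Can a third member $v_1+v_2$ of the pencil of vector fields have a meromorphic first integral as well? And if every field $v_1+cv_2$, with $c\in\CC$, has one, must the surface be smooth?

\appendix
\section{Proof of Proposition \ref{numbers}}\label{appendix}

We omit the subscript $\nu$ in formulas that hold for both types. Put
\[ h=y(\varepsilon_1+\varepsilon_2)-(\varepsilon_1-\varepsilon_2),\qquad\text{so that}\qquad h_\one=\frac{123}{121},\quad h_\two=\frac{243}{123}. \]
The definition of $\gamma^\pm$ gives
\[ \gamma^-=(0,0,\delta),\qquad \gamma_3^+=0,\qquad \gamma_1^++\gamma_2^+=\delta,\qquad \gamma_1^+-\gamma_2^+=\delta y-h. \]
Hence
\[ r^-=-\frac{\delta y}3,\qquad r^+=-\frac{\delta y-h}2+\frac{\delta y}6=\frac h2-\frac{\delta y}3. \]
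Using $2\delta/3=20/13$ and $123^2-121^2=488$, we obtain
\[
\renewcommand{\arraystretch}{2.2}
\begin{array}{c|c|c|c}
\text{type} & r^+-r^-=\dfrac h2 & r^++r^-=\dfrac h2-\dfrac{20y}{13} & 1-y^2\\ \hline
\one & \dfrac{123}{2\cdot121} & -\dfrac{27\cdot123}{26\cdot121} & -\dfrac{488}{121^2}\\
\two & \dfrac{243}{2\cdot123} & -\dfrac{1681}{26\cdot123} & \dfrac{488}{123^2}
\end{array}
\]
In particular $r^++r^-\neq0$, and the stated values of $s_\one$ and $s_\two$ follow.

\medskip
\noindent$\bullet$ \textbf{[N.0]}: The six numbers $\varepsilon_{\nu,i}$ add up to $14/5$. So
\[ \sum_\nu(\kappa_\nu^++\kappa_\nu^-)=\frac1n\Big(\frac{14}5-4\delta\Big)=\frac{10}{209}\cdot\Big(-\frac{418}{65}\Big)=-\frac4{13}=2-\delta. \]

\noindent$\bullet$ \textbf{[N.1]}: From the table,
\[ \sum_\nu\frac{(r_\nu^+)^2-(r_\nu^-)^2}{\lambda_\nu}=\frac8n\cdot\frac{27\cdot123^2-243\cdot1681}{52\cdot488}. \]
Both products in the numerator equal $3^5\cdot41^2$, so the sum is zero.

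\medskip
\noindent$\bullet$ \textbf{[N.2]}: We have $c_1^2=\frac14+\frac{y^2}{36}-\frac y6$, $c_2^2=\frac14+\frac{y^2}{36}+\frac y6$ and $c_3^2=\frac{y^2}9$. Therefore
\begin{align*}
\sum_i(\gamma_i^+-\gamma_i^-)c_i^2
&=\delta\Big(\frac14+\frac{y^2}{36}\Big)-\frac y6(\delta y-h)-\frac{\delta y^2}9\\
&=\frac{\delta(1-y^2)}4+\frac{hy}6.
\end{align*}
Next,
\[ \sum_\nu\frac{h_\nu y_\nu}{1-y_\nu^2}=\frac{-123^2+243\cdot121}{488}=\frac{14274}{488}=\frac{117}4. \]
Dividing the first formula by $\lambda=n(1-y^2)/8$ and summing over the two types gives
\[ \sum_\nu\frac1{\lambda_\nu}\sum_i(\gamma_{\nu,i}^+-\gamma_{\nu,i}^-)\,c_{\nu,i}^2
=\frac{4\delta}n+\frac4{3n}\cdot\frac{117}4=\frac{4\delta+39}n. \]
Since $\delta(n-4)=\frac{30}{13}\cdot\frac{169}{10}=39$, the right side equals $\delta$. \qed

\end{document}
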